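\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\NN}{\mathbb N}
\newcommand{\prob}{\mathbf P}
\newcommand{\C}{\mathcal C}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\cc}{\mathsf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\bt}{\bar\tau}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Six dimensional percolation]{The scaling limit and the one-arm probability in six dimensional percolation}
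\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study critical percolation on a sufficiently spread-out, finite range lattice in dimension six, the upper critical dimension. We prove that large clusters converge to super-Brownian motion, both as measures and as sets, and that the origin is connected to distance $r$ with probability asymptotic to a constant times $r^{-2}(\log r)^{11/21}$. We also show that hyperscaling fails by a factor of exactly $\log r$, with a constant that does not depend on the range of the lattice.
\end{abstract}
\maketitle

\section{\bf Introduction}

Critical percolation on $\Z^d$ is expected to resemble critical branching random walk when $d>6$, and not to resemble it when $d<6$. In dimension six, physicists predict that the resemblance survives once each quantity is corrected by a power of a logarithm \cite{EGG}. It is accordingly conjectured that large critical clusters in $\Z^6$ converge to super-Brownian motion under a logarithmically corrected scaling, see \cite[\S III.1]{H3}. We prove this conjecture for the {\em spread-out lattice}. This is the graph on $\Z^6$ in which $x\sim y$ when $0<\|x-y\|_1\le L$, where $L$ is large and fixed.

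Let $\NN$ be the canonical measure of super-Brownian motion in $\R^6$ started at $0$, and let $\mu$ be its total occupation measure. We normalize it so that $\NN(1-e^{-\mu(\phi)})=U_\phi(0)$ for continuous compactly supported $\phi\ge0$, where $U_\phi\ge0$ solves
\begin{equation}\label{sbm}
U+\tfrac12G_0*U^2=G_0*\phi,\qquad G_0(x)=(4\pi^3|x|^4)^{-1}.
\end{equation}
The support of $\mu$ is compact and contains $0$, and $\NN(\supp\mu\not\subset[-s,s]^6)=U_*s^{-2}$ for a constant $U_*\in(0,\infty)$, see \cite{LG}. Write $\C$ for the cluster of the origin, $Q_r=\{-r,\dots,r\}^6$, and $\partial Q_r$ for the vertices of $Q_r$ with a neighbor outside it.

\begin{theorem}\label{arm}
For every sufficiently large $L$ there is $b_0=b_0(L)\in(0,\infty)$ such that
\[
\prob_{p_c}(0\lr x)\sim b_0\frac{(\log|x|)^{1/21}}{|x|^4},\qquad
\prob_{p_c}(0\lr\partial Q_r)\sim U_*\sqrt{\frac{7b_0}{32}}\,\frac{(\log r)^{11/21}}{r^2}
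\]
as $|x|\to\infty$ and $r\to\infty$.
\end{theorem}

\begin{theorem}\label{limit}
Let $\zeta_r=4\pi^3\sqrt{32b_0/7}\,r^4(\log r)^{-10/21}$ and $\mu_r=\zeta_r^{-1}\sum_{x\in\C}\delta_{x/r}$. Under $\prob_{p_c}(\,\cdot\mid0\lr\partial Q_r)$ the pair $(\mu_r,\C/r)$ converges in law to $(\mu,\supp\mu)$ under $\NN(\,\cdot\mid\supp\mu\not\subset[-1,1]^6)$, in the product of the weak and the Hausdorff topologies.
\end{theorem}

In particular,
\[
\frac{\prob_{p_c}(0\lr\partial Q_r)^2}{\prob_{p_c}(0\lr re_1)}\sim\frac{7U_*^2}{32}\,\log r ,
\]
with a constant independent of $L$. Hyperscaling predicts that this ratio is bounded when $d<6$, and in high dimensions it has order $r^{d-6}$. The closest earlier results are the following.
\begin{itemize}
\item For spread-out lattices with $d>6$, Hara and Slade \cite{HS} proved mean-field behavior, and Kozma and Nachmias \cite{KN} showed that the one-arm probability has order $r^{-2}$. The super-Brownian limit and sharp one-arm asymptotics in high dimensions were obtained recently in \cite{BRH,CCFK,CCHS2}.
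\item Hutchcroft \cite{H2,H3} found the logarithmic corrections for hierarchical and long-range percolation at their critical dimensions, and a superprocess limit for the latter. There the two-point function has no logarithmic correction, and the exponents differ from ours.
\item Gao \cite{Gao} determined a logarithmic one-arm correction for the metric-graph loop soup in $\Z^6$, a model with an explicit two-point function.
\end{itemize}

\subsection{Percolation at the upper critical dimension}
On the way we obtain the following asymptotics, which agree with the predictions of Essam, Gaunt and Guttmann \cite{EGG}.

\begin{theorem}\label{thermo}
For every sufficiently large $L$ there are $b_1,b_2,b_3\in(0,\infty)$ such that, as $\epsilon=p_c-p\downarrow0$ and $n\to\infty$,
\begin{gather*}
\E_p|\C|\sim b_1\epsilon^{-1}|\log\epsilon|^{2/7},\qquad
\Big(\frac{\E_p\sum_{x\in\C}|x|^2}{\E_p|\C|}\Big)^{1/2}\sim b_2\epsilon^{-1/2}|\log\epsilon|^{5/42},\\
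\prob_{p_c}(|\C|\ge n)\sim b_3n^{-1/2}(\log n)^{2/7}.
\end{gather*}
\end{theorem}

We need $L$ to be large so that the interaction is weak at the first scale. The nearest-neighbor lattice and the supercritical phase are not treated.

\subsection{Outline of the proof}
We increase $p$ to $p_c$ and follow three numbers. Informally, $A$ is the probability that two large neighboring clusters avoid each other, $V$ is the weight of a branch point, and $\ZZ$ is the amplitude of the two-point function. Put $g=V^2\ZZ^3/64\pi^3$ and $t=\log\E|\C|$. We show that, up to summable errors,
\[
\frac{d\log A}{dt}=-\frac g2,\qquad\frac{d\log V}{dt}=-g,\qquad\frac{d\log\ZZ}{dt}=\frac g{12}.
\]
Hence $g\sim4/7t$, which gives all the exponents. Since $\ZZ\to\infty$, the usual diagrammatic bounds grow with the scale, although the true interaction $g$ decays. We deal with this in three steps.
\begin{enumerate}
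\item We show that a long path forgets an obstacle near its starting point, except for a multiplicative factor. For this we explore a cluster while postponing the vertices of the obstacle, which gives an exact linear equation. Its iterates diverge logarithmically. After the constant solution is subtracted they converge, provided that the three-point function is small at each single scale. No sum over scales is needed.
\item The error in the first step is a power of a ratio of scales. It therefore beats the logarithms lost in the BK inequality once that ratio is a high power of the logarithm.
\item The few remaining scales are handled by a regularity property of clusters. The result is that a cluster acts on a distant path as a potential of strength $V$. This gives both the flow above and equation (\ref{sbm}).
\end{enumerate}

Several ideas are borrowed. Bootstrapping in $p$ by comparison with random walk is as in \cite{HS,DMPS}. Deriving logarithms from second-order corrections to a flow of moments is the strategy of \cite{H2,H3}. For $d>6$, statements related to the first step were proved by other methods in \cite{ASS,BR,CCHS1}. Regular clusters come from \cite{KN}, and Lemma \ref{lowmass} plays the role of Theorem 2 there. The entropy bound is that of Dewan and Muirhead \cite{DM}, which was applied to high dimensional arm events in \cite{EGPS}.

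\subsection{Notations}
Let $N$ be the degree, $J(x)=\one_{x\sim0}/N$, $M_2(f)=\sum_x|x|^2f(x)$ and $\sigma^2=M_2(J)$. We write $p=1-e^{-\beta/N}$ and use the monotone coupling. When $\beta'<\beta$ are given, a $\beta$-open edge which is not $\beta'$-open is called {\em late}. Let $B_r(x)$ be the Euclidean ball, $B_r=B_r(0)$, $\jb x=\max(|x|,L)$ and $X_f(K)=\sum_{x\in K}f(x)$.

We write $\C^S(x)$ for the cluster of $x$ after the vertices of $S$ are deleted. It is empty if $x\in S$. Put $\tau^S(x,y)=\prob(y\in\C^S(x))$ and $\tau^Sf(x)=\sum_y\tau^S(x,y)f(y)$. We omit $S$ when it is empty, and set $\tau(x)=\tau(0,x)$, $\chi=\E|\C|$, $\tau_3(x,y,z)=\prob(x\lr y\lr z)$ and $\gamma(r)=\prob(\C\not\subset B_r)$.

We freely use the BK and tree-graph inequalities, exponential decay for $\beta<\beta_c$, and the divergence of $\chi$ at $\beta_c$, see \cite{AN,G}. Russo's formula and BK give, for $T\subset S$,
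\begin{gather}
\partial_\beta\tau(x,y)=\sum_{u,v}J(v-u)\,\E\big[\one_{x\in\C(u)}\tau^{\C(u)}(v,y)\big]\le\tau*J*\tau(y-x),\label{russo}\\
\tau^T(x,y)-\tau^S(x,y)\le\sum_{s\in S\setminus T}\tau^T(x,s)\tau^T(s,y).\label{cut}
\end{gather}
Constants $c,C$ do not depend on $L$, except in chapter \ref{s:limit}.

\subsection{Organization}
Chapter \ref{s:boot} states the bootstrap hypothesis and our main estimate, Theorem \ref{key}. Assuming this estimate, we close the bootstrap in chapter \ref{s:close} and prove Theorems \ref{arm}--\ref{thermo} in chapter \ref{s:limit}. Chapter \ref{s:mix} contains the mixing theorem, which we use in chapter \ref{s:key} to prove Theorem \ref{key}.

\section{\bf The bootstrap scheme}\label{s:boot}

\subsection{Statement of the main estimate}
For $\beta<\beta_c$ define
\[
A=\frac{\partial_\beta\chi}{\chi^2},\quad V=\frac{\E|\C|^2}{\chi^3},\quad\lambda=\frac1\chi+\frac{M_2(\tau)}{\sigma^2\chi^2},\quad\ZZ=\frac{12}{\lambda\sigma^2},\quad g=\frac{V^2\ZZ^3}{64\pi^3}.
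\]
At $\beta=0$ we have $A=V=\lambda=1$. A dot denotes the derivative in $t=\log\chi$. Define $\EE$ by the first identity below. The second then follows by differentiation.
\begin{equation}\label{defE}
\chi\dot\tau=A^{-1}\partial_\beta\tau=\tau*J*\tau+\EE,\qquad\dot\lambda=M_2(\EE)/(\sigma^2\chi^3).
\end{equation}
For $r\ge L$ put $\ell_r=L^6+\log(r/L)$, $a_r=\ell_r/L^6$ and $Z_r=L^{-2}a_r^{1/21}$. Define $\xi=\xi(\beta)\ge L$ by $Z_\xi\xi^2=\chi$, and write $\ell,a,Z$ for the values at $r=\xi$. Fix $\alpha=1/100$ and $m=10^7$, and put
\[
\bt(x)=ZL^2\one_{x=0}+Z\jb x^{-4}(1+|x|/\xi)^{-m},\qquad\psi(x)=\jb x^{-4+\alpha},\qquad\kappa=\ell^{-1/30}.
\]
We choose a small $\delta>0$, then various large exponents, and $L$ last. Note that $\ell\ge L^6$. We use two kinds of inequalities:
\begin{itemize}
\item $X\lesssim Y$, or $X=\tO(Y)$, means $|X|\le\ell^{C\delta}Y$ with $C$ independent of $\delta$;
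\item $X\preceq Y$ means $|X|\le\ell^CY$. Thus $L$, $Z^{\pm1}$ and $\log\xi$ are all $\preceq1$.
\end{itemize}
Hypothesis (H) at $\beta$ consists of the following.
\begin{itemize}
\item[(H1)] $\tau\le\ell^\delta\bt$.
\item[(H2)] $\tau_3(x_1,x_2,x_3)\le\ell_r^{-2/5}r^{-2}R^{-4}(R/r)^{\alpha/2}$ for distinct points, where $r$ and $R$ are the smallest and the largest of the $\jb{x_i-x_j}$, $i\ne j$.
\item[(H3)] $\hat\tau(k)\le\ell^2|k|^{-2}$ for $k\in[-\pi,\pi]^6$.
\item[(H4)] $Aa^{2/7}$, $Va^{4/7}$ and $\lambda a^{1/21}$ lie in $[\ell^{-\delta},\ell^\delta]$.
\end{itemize}
Under (H) we have $\ell^{-1}\lesssim V^2Z^3\lesssim\ell^{-1}$, and dyadic summation gives
\begin{equation}\label{conv}
\textstyle\sum_x\bt(x)\le C\chi,\qquad\bt*J*\bt(x)\le C\chi\bt(x)\min(1,\jb x/\xi)^2.
\end{equation}
By translation invariance,
\begin{equation}\label{positive}
\textstyle\hat\tau(k)=\E\big[\,|\C|^{-1}|\sum_{x\in\C}e^{ik\cdot x}|^2\big]>0.
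\end{equation}

\begin{theorem}\label{key}
There is $M_*$ such that the following holds for large $L$. Assume (H) on $[0,\beta]$.

{\rm(a)} We have $\sum_x(1+|x|^2/\xi^2)|\EE(x)|\lesssim\chi^2/\ell$, and
\[
\EE(x)\lesssim\ell^{-1/7}\chi\bt(x)\min(1,\jb x/\xi),\qquad
|\partial_\beta\log\hat\tau(k)|\le C(1+|k|\xi)^\alpha\sqrt{\chi\hat\tau(k)}.
\]

{\rm(b)} If $\xi\le\ell^{M_*}$, then $A=1+\tO(1/\ell)$ and $\dot V=\tO(1/\ell)$.

\noindent In the remaining parts assume $\xi\ge\ell^{M_*}$.

{\rm(c)} We have
\begin{align*}
M_2(\EE)&=-V^2\chi^2M_2(\tau\cdot(\tau*\tau))+\tO(\kappa\chi^2\xi^2/\ell),\\
\dot V/V&=-6V^2\tau^{*4}(0)/\chi+\tO(\kappa/\ell).
\end{align*}
Moreover, there is $\rho\le\xi/\ell$ such that $\log A+V^2\nabla$ varies by $\tO(\kappa/\ell)$ over the time interval $[t-1,t]$, where $\nabla=\sum_{|z|>\rho}\tau(z)\,\tau*\tau(z)$ and $\rho$ is kept fixed.

{\rm(d)} If the $x_i$ are at least $\xi\ell^{-1001}$ apart, then $\tau_3(x_1,x_2,x_3)\lesssim V\sum_z\prod_i\bt(z-x_i)$.

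{\rm(e)} Let $f$ be finitely supported, with $0\le\xi^4f\le\ell$, and let $\xi^4f$ be $\ell/\xi$-Lipschitz. Then $u(x)=\E[1-e^{-X_f(\C(x))}]$ satisfies
\[
u+\tfrac12V\tau*u^2-\tau*f\lesssim\kappa V\,\bt*(\bt*f)^2+\ell^{-2}\xi^{-2}.
\]
\end{theorem}

\subsection{Rough estimates}
The first lemma is the entropy bound of \cite{DM}.

\begin{lemma}\label{entropy}
Let $\frac12\le\beta',\beta\le\beta_c$, and let $\prob'$ be obtained from $\prob_\beta$ by changing the parameter of some edges to $\beta'$. Suppose that $F\in[0,1]$ is determined by an exploration which, under one of the two measures, reveals on average at most $Nn$ of these edges. Then $(\sqrt{\E F}-\sqrt{\E'F})^2\le C(\beta-\beta')^2n$.
\end{lemma}
\begin{proof}
The left side is at most the squared Hellinger distance between the two laws of the exploration, hence at most their relative entropy in either direction. By the chain rule each revealed edge whose parameter was changed contributes at most $C(\beta-\beta')^2/N$.
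\end{proof}

From now on assume (H) on $[0,\beta]$. Let $\beta_r$ be the parameter at which $\xi=r$, with $\beta_r=0$ for $r\le L$ and $\beta_r=\beta$ for $r\ge\xi$. Since $d\beta=dt/(A\chi)$, (H4) gives
\begin{equation}\label{gap}
\beta-\beta_r\le\ell_{r\vee L}\,r^{-2}.
\end{equation}

\begin{lemma}\label{radius}
Let $\beta'\le\beta$, $\xi'=\xi(\beta')$ and $\eta=10^{-5}$. Then
\begin{enumerate}
\item[(i)] $\gamma_{\beta'}(j\ell^3\xi')\le\ell^{-j\ell/3}$ for $j=1,2,\dots$;
\item[(ii)] $\gamma(r)\le\ell^{10}r^{-2}$ for all $r$;
\item[(iii)] $\gamma_{\beta'}(r)\le\ell^{-7}r^{-2}$ for $r\ge\xi'\ell^{\eta/2}$;
\item[(iv)] $\prob(0\lr z,\ \C\not\subset B_R)\preceq\psi(z)R^{-\alpha}$ for $R\le\ell^4\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\beta''<\beta'$, $d=\beta'-\beta''$ and $R\ge2L$. On a simple $\beta'$-open path from $0$ which leaves $B_{r+4R}$, look for the first late edge starting outside $B_R$. Either it exists and ends in $B_{4R}$, or the path has a $\beta''$-open stretch of radius more than $R$ which begins at $0$ or at the end of a late edge. By BK,
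\begin{equation}\label{late}
\gamma_{\beta'}(r+4R)\le d\,\gamma_{\beta'}(r)\sum_{|y|>R}\tau_{\beta'}(y)+(1+d\chi(\beta'))\gamma_{\beta''}(R).
\end{equation}

(i) Let $\gamma_i$ refer to the parameter with $\xi=\xi'\ell^{-2i}$, and let $R_i=\ell\xi'(5\ell)^{-i}$. Apply (\ref{late}) $\lceil\ell\rceil$ times. By (H1) and (\ref{gap}) we get $\gamma_i(5\ell R_i)\le\ell^{-\ell}+\ell^7\gamma_{i+1}(5\ell R_{i+1})$. The parameter is $0$ once $\ell^{2i}\ge e^\ell$, so $\gamma_{\beta'}(5\ell^2\xi')\le\ell^{-\ell/2}$. Since $|B_{\ell^3\xi'}|\le e^{7\ell}$, cutting a path at its successive exits and applying BK proves (i).

(ii) This is trivial for $r\le2L\ell^3$ and follows from (i) for $r\ge\ell^3\xi$. Otherwise apply Lemma \ref{entropy} with $\xi'=r\ell^{-3}$ and $n=\chi(\beta')$, together with (i) and (\ref{gap}).

(iii) Now let $\gamma_i$ refer to $\xi=\xi'\ell^{-\eta i}$, and let $r_i=8^{-i}r$. By (\ref{late}), (H1) and the choice of $m$, we have $\gamma_i(r_i)\le\ell^{2-20(i+1)}\gamma(r_i/2)+\ell^2\gamma_{i+1}(r_{i+1})$. Iterate and use (ii).

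(iv) By (H1) we may assume $|z|\le R$ and $R\ge\ell^4L$. Let $\B$ be the $\beta_r$-cluster of $0$, with $r=R/4\ell^3$. By (i) we may assume $\B\subset B_{R/4}$. By (\ref{russo}), $\prob(z\in\C\setminus\B)\preceq R^{-2}\jb z^{-2}$. If instead $z\in\B$, then a late edge leads from $\B$ to an arm of length $R/2$. This has probability at most $(\beta-\beta_r)\E[|\B|\one_{z\in\B}]\gamma(R/2)\preceq R^{-2}\jb z^{-2}$.
\end{proof}

Fix an exponent $M$ and let $r_*=L\vee\xi\ell^{-M}$. A set $S$ is {\em thin} if $|S\cap B_r(y)|\le C\ell^3r^4$ for all $y$ and all $r\ge L$. It is {\em regular} if in addition $|S\cap B_r(y)|\le C\ell^{-1/8}r^4$ for all $y$ and all $r\ge r_*$. Both properties pass to subsets and, after changing $C$, to a union of two sets.

\begin{lemma}\label{regular}
We have $\prob(\C\text{ is not thin})\le\ell^{-\ell/4}$ and
$\E[|\C|;\ \C\text{ is not regular}]\le\chi e^{-\ell^{1/200}}$.
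\end{lemma}
\begin{proof}
Let $Y$ be the largest intersection of a cluster with a given ball of radius $2r$, and let $n$ be the least integer with $\prob(Y\ge n)\le1/e$. Hutchcroft's universal tightness theorem \cite[Theorem 2.2]{H1} states that $\prob(Y\ge sn)\le e^{-s/9}$ for $s\ge1$. Also $(n-1)^3/e$ is at most the sum of $\tau_3$ over triples in the ball. By (H1) and (H2) we get $n\le\ell r^4$ for $r\ge L$, and $n\le C\ell^{-2/15}r^4$ for $r\ge r_*$.

Take a union bound over dyadic $r$ and over balls covering $B_{\ell^4\xi}$. There are at most $e^{C\ell}$ balls, and at most $\ell^C$ of them have $r\ge r_*$. With Lemma \ref{radius}(i) this proves the first claim. It also shows that all clusters meeting $B_\xi$ are regular, except with probability $\exp(-c\ell^{1/120})$. For the second claim, average the root over $B_\xi$ and use Cauchy--Schwarz. By BK, $\E(\sum_{x\in B_\xi}|\C(x)|)^2\le(|B_\xi|\chi)^2+|B_\xi|\E|\C|^3\preceq(|B_\xi|\chi)^2$.
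\end{proof}

Since $\xi\le Le^\ell$, a probability of $\ell^{-c\ell}$ is smaller than any power of $1/\xi$. We discard such events without further comment. Thus clusters are thin, and $\beta'$-clusters have radius at most $\ell^3\xi(\beta')$.

\section{\bf Closing the bootstrap using Theorem \ref{key}}\label{s:close}

We show that (H) on $[0,\beta]$ implies (H) at $\beta$ with a factor $2$ to spare. Now (H) holds at $\beta=0$, and by exponential decay only finitely many of the inequalities (H1) and (H2), up to translation, matter on a compact subinterval of $[0,\beta_c)$. By continuity it will follow that {\em (H) holds for all $\beta<\beta_c$}.

\subsection{Comparison with random walk}
By (\ref{defE}) and Theorem \ref{key}(a) we have $\dot\lambda/\lambda\lesssim1/\ell$. We use the standard bounds $1-\hat J(k)\asymp\min(1,L^2|k|^2)$ and $J^{*n}(x)\le CL^{-6}n^{-3}e^{-c|x|^2/nL^2}$.

\begin{lemma}\label{fourier}
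Let $y=\hat\tau(k)/\chi$, $v=\lambda\chi(1-\hat J(k))$ and $\tilde y=(\hat J(k)+v)^{-1}$. Then $y-\tilde y\lesssim\ell^{-1/2}$ and $\hat\tau(k)\le\frac12\ell^2|k|^{-2}$.
\end{lemma}
\begin{proof}
Both $y$ and $\tilde y$ lie in $(0,1]$ and solve $\dot y=\hat Jy^2-y+\tO(1/\ell)$. So $w=y-\tilde y$ vanishes at $t=0$ and satisfies
\[
\dot w=(\hat J(y+\tilde y)-1)w+\tO(1/\ell).
\]
By the definition of $\lambda$, the Taylor expansions of $y$ and $\tilde y$ in $k$ agree to third order. Hence $w\lesssim(|k|\xi)^4\lesssim1/\ell$ while $v\le\ell^{-1/2}$. From then on $v$ reaches $10$ within time $\frac12\log\ell+C$. The coefficient of $w$ is at most $1$, so $w\lesssim\ell^{-1/2}$ in this period. Afterwards the coefficient is at most $-\frac12$. This proves the first claim, and shows that $y\lesssim1/\ell$ at the time $t_0$ when $v=\ell$.

Up to time $t_0$ we have $\hat\tau(k)\le\chi\le\ell^{1.1}|k|^{-2}$ and $|k|\xi\le\ell$. After $t_0$, and as long as $\hat\tau(k)$ has not doubled, Theorem \ref{key}(a) gives
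\[
\big|\tfrac d{dt}\log\hat\tau(k)\big|\le CA^{-1}(1+|k|\xi)^\alpha\sqrt y\le\ell(t_0)^{-1/6}e^{-(t-t_0)/3}.
\]
So it never doubles.
\end{proof}

This improves (H3). Let $s=1/\chi$ and $s_0=\min(1,s\ell^{1/20})$, and let $\lambda_0\ge s_0$ be the value of $\lambda$ when $\chi=1/s_0$. Then $\lambda_0=\lambda(1+\tO(1/\ell))$. Define $G=\lambda_0^{-1}\sum_{n\ge0}(1-s/\lambda_0)^nJ^{*n}$. It satisfies $-\partial_sG=G*J*G$ at fixed $\lambda_0$, and for $x\ne0$,
\begin{equation}\label{Gbound}
G(x)\le C\ZZ\jb x^{-4}\exp(-c|x|\sqrt{\ZZ/\chi}).
\end{equation}
In particular $G\lesssim\bt$.

\begin{lemma}\label{clt}
If $x\ne0$ and $\jb x\ge\xi\ell^{-1/80}$, then $\tau(x)-G(x)\lesssim\ell^{-1/7}(\bt(x)+Z\xi^{-4})$. Also $\|\tau-G\|_1\lesssim\ell^{-1/40}\chi$.
\end{lemma}
\begin{proof}
Regard $D_j=\tau*(J*\tau)^{*(j-1)}-G*(J*G)^{*(j-1)}$ as a function of $s'\in[s,s_0]$, with $\lambda_0$ fixed. Then $-\partial_{s'}D_j=jD_{j+1}+\EE_j$, where $\EE_j=j\EE*(J*\tau)^{*(j-1)}$. Hence
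\[
D_1(s)=\sum_{j=1}^3\Big[(s_0-s)^{j-1}D_j(s_0)+\int_s^{s_0}(s'-s)^{j-1}\EE_j\,ds'\Big]+3\int_s^{s_0}(s'-s)^2D_4\,ds'.
\]
The terms at $s_0$ vanish if $s_0=1$. Otherwise by (\ref{conv}) they are $\lesssim\bt_{s_0}(x)\lesssim\ell^{-m/80}\bt(x)$. The terms with $\EE_j$ are $\lesssim\ell^{-1/7}\bt(x)$. By Lemma \ref{fourier}, and the Hausdorff--Young inequality applied to $(\tau+G)\one_{x\neq0}\in\ell^{7/5}$, at each $s'$ we have
\[
\|D_4\|_\infty\lesssim(\ell^{-1/2}\chi)^{1/2}\int|\hat J|^3(\hat\tau+\hat G)^{7/2}\,dk\lesssim\ell^{-1/4}\chi^4\xi^{-6}.
\]
So the last term is $\lesssim\ell^{-1/4+1/10}Z\xi^{-4}$. For the second claim use the first one when $\xi\ell^{-1/80}\le\jb x\le\xi\ell^{1/80}$, and $\tau,G\lesssim\bt$ elsewhere. (If $s_0=1$, the first claim holds at $x=0$ as well.)
\end{proof}

\subsection{The flow}
While $\xi\le\ell^{M_*}$ we have $t\le C\log L$. So $A$, $V$ and $\lambda$ stay in $[\frac12,2]$ and $g\asymp L^{-6}$. Assume now that $\xi\ge\ell^{M_*}$.

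In the sums $\tau^{*4}(0)$ and $M_2(\tau\cdot(\tau*\tau))$, each factor $\tau$ is summed against a kernel with at most a logarithmic singularity. By Lemma \ref{clt} we may replace $\tau$ by $G$ with relative error $\tO(\ell^{-1/40})$. In Fourier space the sums become the integrals of $\hat G^4$ and of $2\hat G|\mathrm{grad}\,\hat G|^2$. Both converge at the scale $|k|\asymp1/\xi$, where $1/\hat G=s+|k|^2/\ZZ$ to the same accuracy. The unit sphere has area $\pi^3$, so up to factors $1+\tO(\ell^{-1/40})$,
\begin{align*}
\tau^{*4}(0)&=\frac{\ZZ^3\chi}{64\pi^3}\int_0^\infty\frac{k^5\,dk}{(1+k^2)^4}=\frac16\cdot\frac{\ZZ^3\chi}{64\pi^3},\\
M_2(\tau\cdot(\tau*\tau))&=\frac{\ZZ^2\chi}{64\pi^3}\int_0^\infty\frac{8k^7\,dk}{(1+k^2)^5}=\frac{\ZZ^2\chi}{64\pi^3}.
\end{align*}
The first formula also holds for $J*\tau^{*4}(0)$. By (\ref{defE}) and Theorem \ref{key}(a), $\dot\nabla=3J*\tau^{*4}(0)/\chi+\tO(\ell^{-1/7}Z^3)$. Theorem \ref{key}(c) now gives, with errors $O(\ell^{-51/50})$,
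\[
\frac{\dot V}V=-g,\qquad\frac{\dot\ZZ}\ZZ=\frac g{12},\qquad\log\frac{A(t)}{A(t')}=-\frac12\int_{t'}^tg\quad(t-1\le t'\le t).
\]
Therefore $\frac d{dt}g^{-1}=\frac74+O(\ell^{-1/60})$. We get $g\asymp1/\ell$, with constants independent of $L$. The errors have total integral $O(L^{-c})$, so each of
\begin{equation}\label{invariants}
Ag^{-2/7},\qquad Vg^{-4/7},\qquad\ZZ g^{1/21}
\end{equation}
stays within a factor $2$ of its value at $\xi=\ell^{M_*}$. This proves (H4) with a constant in place of $\ell^\delta$.

\subsection{The two-point and three-point bounds}
Now $\ZZ\asymp Z$. By (\ref{Gbound}) and Lemma \ref{clt}, $\tau(x)\le C\bt(x)$ when $\xi\ell^{-1/80}\le\jb x\le\xi\ell^\delta$. For smaller $x\neq0$ put $r=\jb x\ell_{\jb x}^{1/100}$. Integrating the bound $\dot\tau(x)\lesssim\bt(x)\jb x/\xi$ gives
\begin{equation}\label{freeze}
0\le\tau(x)-\tau_{\beta_r}(x)\le\ell_{\jb x}^{-1/200}Z_{\jb x}\jb x^{-4},
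\end{equation}
and the previous case applies at $\beta_r$.

Next let $|x|\ge\xi\ell^\delta$. This condition also holds at all earlier times. In $\tau*J*\tau(x)$, the terms in which one of the two arguments of $\tau$ is shorter than $|x|/2m$ contribute at most $2(1-1/m)^{-m-4}\chi\ell^\delta\bt(x)$. The others contribute at most $C\ell^{2\delta-(m-2)\delta}\chi\bt(x)$. So $\dot\tau(x)\le7\ell^\delta\bt(x)$. On the other hand $\frac d{dt}\log\bt(x)\ge m/4$. Hence $\tau(x)\le(28/m)\ell^\delta\bt(x)$. This improves (H1), and we have also shown that $\tau(x)\le CZ_{\jb x}\jb x^{-4}$ for $x\ne0$.

Finally consider (H2). The tree-graph inequality now gives
\[
\tau_3\le CZ_r^2Z_Rr^{-2}R^{-4}\le CZ_r^3r^{-2}R^{-4}(R/r)^{\alpha/4}.
\]
This suffices if $a_r\le2$ or $R\ge r\ell_r^{400}$. Otherwise, Lemma \ref{radius}(i) suffices if $R\ge\ell^4\xi$. In the remaining case Theorem \ref{key}(d) applies at $\beta_{r'}$, where $r'=\xi\wedge r\ell_r^{1000}$, and bounds $\tau_3$ there by $\ell_r^{-3/7+C\delta}r^{-2}R^{-4}$. By Russo's formula and BK, $\partial_\beta\tau_3$ is at most a sum of three tree diagrams, each with one line replaced by $\tau*J*\tau$. So $\partial_\beta\tau_3\le\ell r^{-4}$. Between $\beta_{r'}$ and $\beta$ the function $\tau_3$ therefore grows by at most $\ell_r^3r^{-4}r'^{-2}\le\ell_r^{-1}r^{-2}R^{-4}$. Since $3/7>2/5$, this improves (H2) and closes the bootstrap.

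\section{\bf The scaling limit: proof of Theorems \ref{arm}--\ref{thermo} using Theorem \ref{key}}\label{s:limit}

Fix $L$. As $\beta\uparrow\beta_c$, the flow shows that $g\sim4/7t\sim2/(7\log\xi)$ and that the quantities (\ref{invariants}) have finite positive limits. Define $b_0$ by $\ZZ\sim4\pi^3b_0(\log\xi)^{1/21}$. Since $\beta_c-\beta=\int_t^\infty dt/(A\chi)\sim1/(A\chi)$ and $M_2(\tau)/\chi\sim12\chi/\ZZ$, we obtain the first two assertions of Theorem \ref{thermo}.

The asymptotics of the random walk Green function \cite[\S4.3]{LL} give, for $x\ne0$,
\begin{equation}\label{green}
|G(x)-\ZZ G_0(x)|\le CZ|x|^{-4}\big(|x|^{-2}+|x|^2\xi^{-2}+\ell^{-1/2}\big).
\end{equation}
We apply this and Lemma \ref{clt} at the parameter $\beta_r$ of (\ref{freeze}), and let $\beta\uparrow\beta_c$ in (\ref{freeze}). This proves the first assertion of Theorem \ref{arm}.

Now let $r\to\infty$ and choose $\beta<\beta_c$ with $\xi=r\ell_r^{1/200}$. Put
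\[
\vartheta=(V\ZZ r^2)^{-1}\sim\sqrt{7b_0/32}\,r^{-2}(\log r)^{11/21},\qquad\Lambda=\ell^{1/1000}.
\]
We have $\zeta_r\sim V\ZZ^2r^4$, and we may take this as the definition of $\zeta_r$. Since $V\asymp A^2$, we have $(\beta_c-\beta)^2\chi=o(\vartheta)$. By Lemma \ref{entropy} it is enough to compute limits of the form $\vartheta^{-1}\E F(\C)$, with $0\le F\le1$, at the parameter $\beta$.

\begin{lemma}\label{laplace}
We have $\vartheta^{-1}\E[1-e^{-\mu_r(\phi)}]-U_\phi(0)\to0$, uniformly over $C\Lambda$-Lipschitz functions $\phi\ge0$ supported in a fixed ball.
\end{lemma}
\begin{proof}
Apply Theorem \ref{key}(e) to $f(x)=\phi(x/r)/\zeta_r$, and let $U(y)=u(\lfloor ry\rfloor)/\vartheta$. Since $u\le\tau*f$, we have $0\le U(y)\le C\Lambda(1+|y|)^{-4}$. By Lemma \ref{clt} and (\ref{green}) we may replace $\tau$ by $\ZZ G_0$. We obtain
\[
U+\tfrac12G_0*U^2=G_0*\phi+h,\qquad\|h\|_\infty\lesssim\Lambda^2\ell^{-1/100}\to0.
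\]
The function $w=U-U_\phi-h$ equals $-\frac12G_0*[(U+U_\phi)(w+h)]$. It is continuous and vanishes at infinity. It is subharmonic where $w>\|h\|_\infty$ and superharmonic where $w<-\|h\|_\infty$. Hence $|w|\le\|h\|_\infty$.
\end{proof}

\begin{lemma}\label{lowmass}
Let $F\subset O\subset\R^6$, with $F$ compact, $O$ open and bounded, and $0\notin\overline O$. Then $\prob(\C\cap rO\ne\emptyset)\le C\ell^{2\eta}\vartheta$, and
\[
\prob\big(\C\cap rF\ne\emptyset,\ |\C\cap rO|\le\zeta_r\Lambda^{-1/2}\big)=o(\vartheta).
\]
\end{lemma}
\begin{proof}
Let $\beta'$ have $\xi(\beta')=r\ell^{-\eta}$, and put $\chi'=\chi(\beta')$ and $d=\beta-\beta'\le C/(A\chi')$. Since $V\asymp A^2$, we have $d^2\chi'\le C\ell^{2\eta}\vartheta$ and $d^2\zeta_r\le C\ell^{4\eta}$. The first claim follows from Lemmas \ref{entropy} and \ref{radius}(iii).

Let $\prob'$ give parameter $\beta'$ to the edges with both ends in $rO$. Under $\prob'$, a path from $0$ to $rF$ ends with a $\beta'$-open stretch of radius at least $cr$. By considering its last late edge we get
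\[
\prob'(\C\cap rF\ne\emptyset)\le(1+d\chi)\gamma_{\beta'}(cr)=o(\vartheta).
\]
Explore $\C$ and stop when more than $n=\zeta_r\Lambda^{-1/2}$ vertices of $rO$ have been found. This reveals at most $Nn$ modified edges, and none if $\C$ misses $rO$. By Lemma \ref{entropy} the probability in question is at most $o(\vartheta)+Cd^2n\ell^{2\eta}\vartheta\le o(\vartheta)+C\ell^{6\eta}\Lambda^{-1/2}\vartheta=o(\vartheta)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{arm}, \ref{limit} and \ref{thermo}]
Let $\phi,\phi_0\ge0$ be Lipschitz and compactly supported, with $\phi_0=1$ on $O$ and $\phi_0=0$ near the origin. Apply Lemma \ref{laplace} to $\phi$ and to $\phi+\Lambda\phi_0$, and subtract. By Lemma \ref{lowmass},
\begin{equation}\label{hit}
\limsup\vartheta^{-1}\E[e^{-\mu_r(\phi)};\ \C\cap rF\ne\emptyset]\le\NN[e^{-\mu(\phi)};\ \mu(\phi_0)>0].
\end{equation}
Take $F$, $O$ and $\supp\phi_0$ to be thin neighborhoods of the boundary of $[-1,1]^6$. Since $U_*s^{-2}$ is continuous in $s$, we get the upper bound in
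\begin{equation}\label{joint}
\lim\vartheta^{-1}\E[e^{-\mu_r(\phi)};\ 0\lr\partial Q_r]=\NN[e^{-\mu(\phi)};\ \supp\mu\not\subset[-1,1]^6].
\end{equation}
For the lower bound use $\one_{0\lr\partial Q_r}\ge1-e^{-\mu_r(\phi_1)}$ for $\phi_1$ supported outside the cube, and let $\phi_1$ increase to infinity there. The case $\phi=0$ of (\ref{joint}) completes the proof of Theorem \ref{arm}.

By (\ref{joint}) the conditional Laplace functionals of $\mu_r$ converge. By Theorem \ref{arm} the conditional diameter of $\C/r$ is tight. So $\mu_r$ converges in law for the weak topology. Now take $\phi=h\phi_0$ in (\ref{hit}). The right side tends to $0$ as $h\to\infty$. Hence the conditional probability that $\C/r$ meets $F$ while $\mu_r(\phi_0)\le1/h$ tends to $0$ as $r\to\infty$ and then $h\to\infty$. Apply this to finitely many small balls $F$ which cover a large ball minus a small neighborhood of $0$. In a Skorokhod coupling, it follows that with high probability $\C/r$ lies in any given neighborhood of $\supp\mu$. The reverse inclusion follows from weak convergence. This proves Theorem \ref{limit}.

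By Theorem \ref{arm} we may let $\phi$ increase to the constant $1$ in Lemma \ref{laplace}. This gives $\E_{p_c}[1-e^{-|\C|/\zeta_r}]\sim\NN(1-e^{-\mu(1)})\vartheta=\sqrt2\,\vartheta$. Karamata's Tauberian theorem now gives the last assertion of Theorem \ref{thermo}.
\end{proof}

\section{\bf A mixing theorem}\label{s:mix}

In this chapter and the next we assume only (H) on $[0,\beta]$.

\subsection{Postponing an obstacle}
Let $S$ be finite and $v\notin S$. We split $\C(v)$ into pieces. Put $P_0=\C^S(v)$ and $U_i=P_0\cup\dots\cup P_{i-1}$. As long as some vertex outside $U_i$ is joined to $U_i$ by an open edge, let $z_i$ be the lexicographically first such vertex and put $P_i=\C^{U_i}(z_i)$. The $z_i$ are distinct vertices of $S$. Given the past, $P_i$ is a fresh cluster off $U_i$. Define
\[
\K\varphi(S,v)=\E\sum_{i\ge1}\varphi(U_i,z_i),\qquad e(S,v)=\chi^{-1}\E|\C^S(v)|\in[0,1].
\]
If $f$ is bounded and $\varphi(S,v)=\tau^Sf(v)$, then
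\begin{equation}\label{rec}
\varphi+\K\varphi=\tau f(v),\qquad\text{and in particular}\qquad e+\K e=1.
\end{equation}
A {\em weight} is a finite positive combination $\phi$ of functions $(b+|\cdot-x|)^{-s}$, with $b\ge1$ and $0\le s\le6-\alpha$. The average of a weight over a ball centered at $y$ is at most $C\phi(y)$. Put
\[
W_\phi(S,v)=\sum_{z\in S}\psi(z-v)(\phi(v)+\phi(z)).
\]

\begin{lemma}\label{contract}
If $d$ is bounded and $|d+\K d|\le W_\phi$, then $|d|\le2W_\phi$.
\end{lemma}
\begin{proof}
Since $U_i\cup\{z_i\}\subset\C(v)$,
\[
\K W_\phi(S,v)\le\sum_{z\in S}\sum_{z'\ne z}\tau_3(v,z,z')\psi(z'-z)(\phi(z)+\phi(z')).
\]
Fix $z$ and let $D=\jb{z-v}$. Integrating (\ref{russo}) in $\beta$ gives $\tau(v,z)\le L^{-5}$, which handles $z'=v$. For the other $z'$, (H2) bounds $\tau_3(v,z,z')\psi(z'-z)$ by $CL^{-2}\psi(z-v)r^{-6}$ times
\[
\begin{cases}(r/D)^{\alpha/2}&\text{if }r=\jb{z'-z}\le D/2,\\
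(r/D)^{4-\alpha/2}&\text{if }r=\jb{z'-v}\le D/2,\\
(D/r)^{2-3\alpha/2}&\text{otherwise, with }r=\jb{z'-z}.\end{cases}
\]
Summing over dyadic $r$ gives $\K W_\phi\le CL^{-2}W_\phi\le\frac12W_\phi$. Also $\K1\preceq W_1$, so $\K^nd\to0$. Hence $d=\sum_n(-\K)^n(d+\K d)$.
\end{proof}

The exponent $\alpha$ is what makes the first of these dyadic sums converge. The next corollary gains it by subtracting a multiple of $e$.

\begin{corollary}\label{linear}
Let $f$ be bounded and $h=\tau f$. If $|h(z)-h(v)|\le\jb{z-v}^\alpha(\phi(z)+\phi(v))$ for all $z,v$, then $|\tau^Sf(v)-e(S,v)h(v)|\le2\ell^\delta ZW_\phi(S,v)$.
\end{corollary}
\begin{proof}
By (\ref{rec}), the difference $d$ satisfies $d+\K d=\E\sum_ie(U_i,z_i)(h(v)-h(z_i))$. A given $z\in S$ is one of the $z_i$ with probability at most $\tau(v,z)$.
\end{proof}

\subsection{Continuity of the two-point function}

\begin{lemma}\label{holder}
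For $0\le s\le\frac14$ we have $\tau(x)-\tau(y)\preceq|x-y|^s(\jb x^{-4-s}+\jb y^{-4-s})$.
\end{lemma}
\begin{proof}
Fix a smooth radial function on $\R^6$ which equals $1$ on $B_1$ and vanishes outside $B_2$. For $b=1,2,4,\dots$ let $\hat\Upsilon_b(k)$ be its value at $bk$, and let $\Upsilon_b=\one_{\{0\}}$ for $b<1$. Put $\Delta_b=\Upsilon_{b/2}-\Upsilon_b$. We claim that
\begin{equation}\label{band}
\tau*\Delta_b(x)\preceq|x|^{-4}(b/|x|)^{1/3}\qquad\text{for }10b\le|x|\le2\ell^4\xi.
\end{equation}
This suffices. By (H1) and Lemma \ref{radius}(i) we may assume $|x-y|\le c|x|$ and $|x|\le\ell^4\xi$. We then write $\tau=\tau*\Upsilon_{b'}+\sum_{b\le b'}\tau*\Delta_b$ with $b'\asymp|x-y|^{3/4}|x|^{1/4}$. The first term has gradient $\preceq|x|^{-4}/b'$ near $x$, and (\ref{band}) bounds the others.

By (\ref{positive}) there is a bounded $f$ with $\tau*f=\Upsilon_{b/4}$. Put $H=\partial_\beta\tau*f$, so that $\partial_\beta\tau*\Delta_b=H*\tau*\Delta_b$. Let $\theta(y)=b^{-\alpha}(b+|y|)^{-6+\alpha}$. Corollary \ref{linear} applies to $f(x-\cdot)$ with $\phi=Cb^{-\alpha}\theta(x-\cdot)$. We insert it into (\ref{russo}) and use the tree-graph bound $\sum_z\tau_3(0,u,z)\psi(z-u)\preceq\xi^\alpha\bt(u)$. This gives
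\[
H(x)\preceq(\xi/b)^\alpha\,\bt*\theta(x)\preceq(\xi/b)^{2\alpha}(b+|x|)^{-4}.
\]
By Plancherel and (H3), $\|\partial_\beta\tau*\Delta_b\|_2\preceq(\xi/b)^{2\alpha}b$. Integrating in $\beta$, we get for $r\ge b$
\[
\|(\tau-\tau_{\beta_r})*\Delta_b\|_2\preceq(r/b)^{2\alpha}br^{-2}.
\]
Take $r=\frac14|x|^{4/5}b^{1/5}$. The part $\tau_{\beta_r}$ of $\tau$ has mass $\preceq r^2$. For the part $\tau-\tau_{\beta_r}$, use (H1) where the argument of $H$ lies in $B_r$, and Cauchy--Schwarz elsewhere. We find
\[
H*\tau*\Delta_b(x)\preceq(\xi/b)^{2\alpha}\big(r^2|x|^{-4}+(r/b)^{2\alpha}br^{-3}\big)\preceq(\xi/|x|)^{2\alpha}|x|^{-2}(b/|x|)^{1/3}.
\]
Integrate this from $\beta'=\beta_{|x|/2\ell^4}$ to $\beta$. By Lemma \ref{radius}(i) and the rapid decay of $\Delta_b$ we have $\tau_{\beta'}*\Delta_b(x)\preceq b|x|^{-5}$. This proves (\ref{band}).
\end{proof}

\subsection{Statement and proof of the mixing theorem}
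Let $\rho\ge L$. A function $\Theta$ of finite sets is {\em $\rho$-local at $x$} if it depends only on the intersection with $B_\rho(x)$ and
\[
\Theta\preceq1,\qquad\Theta(K\cup\{s\})-\Theta(K)\preceq\jb{s-x}^{-4}.
\]
By (\ref{cut}), $K\mapsto e(K\cap B_\rho(x),x)$ is an example. Define $e(S,x,\Theta)=\chi^{-1}\E[\Theta(K)|K|]$, where $K=\C^S(x)$. A {\em test function} satisfies $0\le f\preceq1$ and $f(x)-f(y)\preceq(|x-y|/\xi)^\alpha$. An {\em observable} is a function of finite sets of one of the forms
\[
\Phi=\xi^{4-4j}X_{f_1}\cdots X_{f_j}\quad(1\le j\le3),\qquad\Phi=\xi^4(1-e^{-X_f/\xi^4}),
\]
built from test functions.

\begin{theorem}\label{mix}
Let $\Theta,\Theta'$ be $\rho$-local at $x,y$. Let $S\subset B_\rho(x)$ and $S'\subset B_\rho(y)$ be thin.

{\rm(i)} With $K=\C^{S\cup S'}(x)$ and $R=\jb{x-y}\wedge\xi$,
\[
\E[\Theta(K)\Theta'(K)\one_{y\in K}]-e(S,x,\Theta)e(S',y,\Theta')\tau(x,y)\preceq(\rho/R)^{\alpha/2}\bt(x-y).
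\]

{\rm(ii)} With $K=\C^S(x)$, every observable $\Phi$ satisfies
\[
\E[\Theta(K)\Phi(K)]-e(S,x,\Theta)\E\Phi(\C(x))\preceq(\rho/\xi)^{\alpha/2}\chi.
\]
\end{theorem}
\begin{proof}
In (i) we may assume $|x-y|\le\ell^4\xi$ and redefine $R=|x-y|$. In (ii) put $R=\xi$. We may assume $R\ge\ell^{20}\rho$. Let $r=\sqrt{\rho R}$.

\smallskip\noindent{\bf Conditioning near $x$.} Let $\B$ be the $\beta_r$-cluster of $x$ off $S$. If $s\in B_\rho(x)$ lies in $K\setminus\B$, then a simple path from $x$ to $s$ has a late edge, and any $y\in K$ is attached to this path at some vertex $w$. Write $Q=\tau*J*\tau$. By BK and (\ref{gap}),
\[
\prob(s\in K\setminus\B,\,y\in K)\preceq r^{-2}\sum_w\big[\tau(x,w)Q(s-w)+Q(w-x)\tau(w,s)\big]\tau(w,y).
\]
This is $\preceq r^{-2}\bt(x-y)$ if $|x-y|\ge2\rho$, and its sum over $y$ is $\preceq r^{-2}\chi$. Therefore
\begin{equation}\label{blob}
\E\big[|\Theta(K)-\Theta(\B)|\one_{y\in K}\big]\preceq(\rho/r)^2\bt(x-y),
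\end{equation}
and the same holds after summing over all $y$. Since $\Phi(K)\preceq|K|$, we may replace $\Theta(K)$ by $\Theta(\B)$ throughout.

Given $\B$, call $w\notin S\cup\B$ {\em active} if a late edge joins it to $\B$. Vertices are active independently, with probabilities $q(w)\preceq r^{-2}J*\one_\B(w)$. Their sum $|q|$ satisfies $|q|\preceq r^2$ and $\E|q|\preceq1$. Starting with $U_1=S\cup\B$, let $w_i$ be the first active vertex outside $U_i$ and put $U_{i+1}=U_i\cup\C^{U_i}(w_i)$. Define $\LL\varphi=\E[\sum_i\varphi(U_i,w_i)\mid\B]$. Then $\chi\LL e=\E[|\C^S(x)\setminus\B|\mid\B]$, so
\begin{equation}\label{Le}
\E[\Theta(\B)\LL e]-e(S,x,\Theta)\preceq\rho/R.
\end{equation}
If a weight $\phi$ is comparable to $\phi(x)$ on $B_{2\ell^3r}(x)$, then
\begin{equation}\label{LW}
\LL W_\phi\preceq\phi(x)\sum_wq(w)\Big[\sum_{z\in S\cup\B}\psi(z-w)+\sum_{w'}q(w')\jb{w-w'}^{-2+\alpha}\Big]\preceq|q|r^\alpha\phi(x).
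\end{equation}
The second sum accounts for the clusters of the earlier active vertices, and both sums are bounded by thinness. Define $\B'$, $q'$ and $\LL'$ in the same way at $y$. The sets $\B$ and $\B'$ lie in distant balls and may be treated as independent. We condition on both.

\smallskip\noindent{\bf One end.} Let $h(v)$ be the probability that $v$ is connected off $S'\cup\B'$ to an active vertex of $\B'$. This is $\LL'$ applied to $(U,w)\mapsto\tau^U(w,v)$. For $v,v'\in B_{3R/4}(x)$ we have
\begin{equation}\label{oneend}
h(v)-\tau(y,v)\LL'e\preceq|q'|r^\alpha R^{-4-\alpha},\qquad h(v)-h(v')\preceq|q'||v-v'|^\alpha R^{-4-\alpha}.
\end{equation}
Both bounds follow from Corollary \ref{linear} and (\ref{LW}). For the first take $f=\one_{\{v\}}$ and $\phi=\ell^C\jb{\cdot-v}^{-4-\alpha}$. For the second take $f=\one_{\{v\}}-\one_{\{v'\}}$ and $\phi=\ell^C|v-v'|^\alpha(\jb{\cdot-v}^{-4-2\alpha}+\jb{\cdot-v'}^{-4-2\alpha})$. Lemma \ref{holder}, with $s=\alpha$ and $s=2\alpha$, verifies the hypothesis of the corollary.

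\smallskip\noindent{\bf Two ends.} Let $\varphi(T,v)$ be defined like $h(v)$, but with $T$ deleted as well. Put $\phi(v)=\sum_wq'(w)\jb{v-w}^{-4}$, so that $\varphi\le h\preceq\phi$. Let $v\in B_{R/2}(x)$. Split the cluster of $v$ off $S'\cup\B'$ into pieces, postponing $T$, and decompose $h(v)$ according to the first piece containing an active vertex. This exploration agrees with the one defining $\K$ unless $\C(v)$ leaves $B_{R/4}(v)$. By Lemma \ref{radius}(iv),
\[
\varphi+\K\varphi-h(v)\preceq\sum_{z\in T}\prob\big(v\lr z,\ \C(v)\not\subset B_{R/4}(v)\big)\phi(z)\preceq R^{-\alpha}W_\phi(T,v).
\]
By (\ref{oneend}) we also have $h(v)-h(z)\preceq(|z-v|/R)^\alpha(\phi(v)+\phi(z))$ for all $z$. So $d_0=\varphi-eh$ satisfies $d_0+\K d_0\preceq R^{-\alpha}W_\phi$ for $v\in B_{R/2}(x)$.

Let $\theta$ be a $4/R$-Lipschitz cutoff which equals $1$ on $B_{R/4}(x)$ and vanishes outside $B_{R/2}(x)$. Replacing $d_0$ by $\theta(v)d_0$ adds the term $\E\sum_i(\theta(z_i)-\theta(v))d_0(U_i,z_i)$, which is also $\preceq R^{-\alpha}W_\phi$. Lemma \ref{contract} gives $\varphi-eh\preceq R^{-\alpha}W_\phi$ for $v\in B_{R/4}(x)$.

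Finally, $\prob(y\in K\mid\B,\B')$ agrees with $\LL\varphi$, except for terms in which an earlier active vertex has an arm of length $R/4$. These contribute $\preceq|q|^2\gamma(R/4)\phi(x)$. By (\ref{LW}) and (\ref{oneend}),
\[
\prob(y\in K\mid\B,\B')-(\LL e)(\LL'e)\tau(x,y)\preceq|q||q'|(r/R)^\alpha R^{-4}.
\]
Multiply by $\Theta(\B)\Theta'(\B')$, take expectations and use (\ref{Le}). This proves (i).

\smallskip\noindent{\bf Observables.} Let $\varphi(T,v)=\E\Phi(\C^T(v))$ and $h(v)=\varphi(\emptyset,v)$. Translation invariance gives $h(z)-h(v)\preceq\chi(|z-v|/\xi)^\alpha$. For disjoint sets $U$ and $P$,
\[
\Phi(U\cup P)-\Phi(U)-\Phi(P)\preceq\xi^{-4}|U||P|(1+|U|/\xi^4)(1+|P|/\xi^4).
\]
The tree-graph inequality gives $\E[\one_{z\in\C}|\C|^j]\preceq\xi^{4j-\alpha}\psi(z)$ for $j=1,2$. Hence $\varphi+\K\varphi-h\preceq\chi\xi^{-\alpha}W_1$, and Lemma \ref{contract} yields $\varphi-eh\preceq\chi\xi^{-\alpha}W_1$. The same bound on $\Phi$ shows that $\E[\Phi(K)\mid\B]-\LL\varphi\preceq|\B|+|q|^2$, which has mean $\preceq r^2$. Now (\ref{Le}) and (\ref{LW}) prove (ii).
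\end{proof}

We record two consequences. The first compares different parameters, and the second is a law of large numbers inside a cluster.

\begin{corollary}\label{stable}
For $S$ and $\Theta$ as above, $e(S,x,\Theta)$ varies by $\preceq(\rho/\xi)^{\alpha/4}$ over the time interval $[t-1,t]$.
\end{corollary}
\begin{proof}
Let $R=\sqrt{\rho\xi}$, which we may assume is at least $\ell^3\rho$. Sum Theorem \ref{mix}(i), with $S'=\emptyset$ and $\Theta'=1$, over $R\ell^{-2}\le|y-x|\le R$. The sum of $\tau(x,y)$ is at least $\ell^{-C}R^2$, by (H1) at $\beta_{R/\ell}$. Over the time interval, both this sum and the sum of the expectations vary by $\preceq R^4/\xi^2$, by (\ref{russo}) and the proof of (\ref{blob}).
\end{proof}

\begin{corollary}\label{lln}
Let $\Theta,\Theta'$ be $\rho$-local at $0$, and write $\bar\Theta=e(\emptyset,0,\Theta)$. Let $w(x,z)$ be a test function in each variable, $j\in\{0,1\}$ and $\rho\le R\le\xi$. Then
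\[
\E\Big[|\C|^j\sum_{x,z\in\C}w(x,z)\big(\Theta(\C)\Theta'(\C-z)-\bar\Theta\bar\Theta'\big)\Big]\preceq\xi^{6+4j}\Big[\Big(\frac R\xi\Big)^\alpha+\frac{\xi^2}{R^2}\Big(\frac\rho R\Big)^{\alpha/4}\Big].
\]
\end{corollary}
\begin{proof}
Partition $\Z^6$ into cubes of side $R$, and average the root over one cube $\Gamma$. In the arguments of $w$, move the root and $z$ to the centers of their cubes. This gives the first error. Put $Y(K)=\sum_{u\in K\cap\Gamma}(\Theta(K-u)-\bar\Theta)$. By translation invariance, what remains is $\preceq|\Gamma|^{-1}\E\sum_K|K|^{2+j}|Y(K)|$ plus the same term for $\Theta'$. The sum is over the clusters meeting $\Gamma$. Theorem \ref{mix}(i) gives $\E\sum_KY(K)^2\preceq|\Gamma|R^2(\rho/R)^{\alpha/2}$. These clusters lie in a ball of radius $\ell^4\xi$, so $\E\sum_K|K|^{4+2j}\preceq\xi^6\E|\C|^{3+2j}\preceq\xi^{16+8j}$. Apply Cauchy--Schwarz.
\end{proof}

\section{\bf Proof of Theorem \ref{key}}\label{s:key}

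\subsection{The Fourier bound and the first scales}
Apply Corollary \ref{linear} to $f(x)=e^{ik\cdot x}$. If $S\subset B_{\ell^3\xi}$ is regular and $v\sim0$, then $\ell^\delta Z\sum_{z\in S}\psi(z-v)\le\xi^\alpha$, provided the exponent defining $r_*$ is large. Hence $|\tau^Sf(v)|\le C\hat\tau(k)(1+|k|\xi)^\alpha$. For thin $S$ the same holds with an extra factor $\ell^C$. By (\ref{russo}),
\[
\partial_\beta\hat\tau(k)=\sum_vJ(v)\,\E\big[\overline{X_f(\C)}\,\tau^\C f(v)\big].
\]
Cauchy--Schwarz, (\ref{positive}) and Lemma \ref{regular} give the last bound in (a).

Suppose $\xi\le\ell^{M_*}$, so that $Z^3\le C/\ell$. By (\ref{russo}), (\ref{cut}) and the tree-graph inequality,
\[
0\le\tau*J*\tau-\partial_\beta\tau\le\tau*P*\tau,\qquad P=\tau\cdot(\tau*J*\tau).
\]
Here $P(x)\lesssim Z^3(\one_{x=0}+\jb x^{-6}(1+|x|/\xi)^{-2m})$, and $\log(2\xi/L)\lesssim1$. So $\sum P\lesssim1/\ell$ and $\tau*P*\tau\lesssim\ell^{-1}\chi\bt\min(1,\jb\cdot/\xi)^2$. This proves (a) and the first claim of (b). Russo's formula also gives
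\begin{equation}\label{russo3}
\partial_\beta\E|\C|^2=3\chi\sum_vJ(v)\,\E[|\C|^2e(\C,v)].
\end{equation}
Replacing $e$ by $1$ changes this by at most $3\chi\sum_zJ*\tau(z)\E[|\C|^2\one_{z\in\C}]\lesssim\chi^4/\ell$. This proves the second claim of (b).

\subsection{Distant parts of an obstacle}
From now on $\xi\ge\ell^{M_*}$. We choose, in this order, scales
\[
\xi\gg R_0\gg\rho\gg\rho'\gg R_1\gg\rho_1\gg\rho_2\gg r_*.
\]
Each ratio is $\ell^M$, where $M$ is large in terms of the earlier choices. Then we take $M_*$ so large that $r_*\gg L$. The exponents implicit in test functions may depend on $\rho$ and $\rho'$, but not on later scales.

We write $\eps$ for any factor $\ell^{C-M'}$, where $M'$ tends to infinity with one of the exponents $M$, and $C$ depends only on the earlier ones. Only finitely many such factors occur, so all of them can be made smaller than $\ell^{-100}$.

If $S$ is regular, dyadic summation gives
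\begin{equation}\label{hits}
\sum_{s\in S\setminus B_{r_*}(x)}\bt(s-x)\le\ell^{-1/14},\qquad
\sum_{\substack{s\in S\\|s-x|,|s-y|>r_*}}\bt(s-x)\bt(s-y)\le\ell^{-1/14}\bt(x-y).
\end{equation}
For an observable $\Phi$ write $u(x)=\E\Phi(\C(x))$. In two cases we assign to $\Phi$ a {\em majorant} $\bar u$, with $u\lesssim\bar u$. If $\Phi=X_f$ or $\Phi=\xi^4(1-e^{-X_f/\xi^4})$, we put $\bar u=\bt*f$. If $\Phi=\xi^{-4}X_{f_1}X_{f_2}$, and a test function $f_*\ge f_1,f_2$ and a function $\nu$ satisfy
\begin{equation}\label{third}
\bt*f_*\lesssim\nu,\qquad\E X_{f_*}(\C(x))^3\lesssim(V\chi^2)^2\nu(x),
\end{equation}
we put $\bar u=\xi^{-4}V\chi^2\nu$.

\begin{lemma}\label{distant}
Let $\Theta\ge0$ be $2\rho_2$-local at $x$ and $r=\rho_1$, or let $\Theta=1$ and $r=\rho_2$. Let $K=\C^S(x)$, $e_1=e(S\cap B_r(x),x,\Theta)$ and $|x-y|\ge R_1/2$. If $S$ is thin, then
\begin{equation}\label{upper}
\E[\Theta(K)\Phi(K)]\le e_1u(x)+\eps\chi,\qquad\E[\Theta(K)\one_{y\in K}]\le e_1\tau(x,y)+\eps\bt(x-y).
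\end{equation}
If $S$ is regular and $\Phi$ has a majorant, then
\begin{align}
e(S,x,\Theta)&=e_1(1+O(\kappa))+O(\eps),\label{slow}\\
\E[\Theta(K)\Phi(K)]&=e_1\big(u+\tO(\kappa\bar u)\big)(x)+O(\eps\chi),\label{armsmooth}\\
\E[\Theta(K)\one_{y\in K}]&=e_1e(S,y)\big(\tau+\tO(\kappa\bt)\big)(x-y)+O(\eps\bt(x-y)).\label{armpoint}
\end{align}
The same holds if $B_r(x)$ is centered at a neighbor of $x$.
\end{lemma}
\begin{proof}
Insert many scales $r=r_1\gg r_2\gg\dots\gg r_n\gg r'$ between $r$ and the next scale in our list. Let $S_j=S\cap B_{r_j}(x)$. By (\ref{blob}) we may evaluate $\Theta$ at the $\beta_{r'}$-cluster of $x$, at a cost $\eps$. This cluster is the same off $S$ and off every $S_j$. All our expectations then decrease with the obstacle, and (\ref{upper}) follows from Theorem \ref{mix}.

Let $S_j\subset T\subset S$. Explore $\C^S(x)$, which determines $\Theta$, and consider the last exit from it of a path to $y$. As in (\ref{cut}),
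\begin{equation}\label{cut2}
\E\big[\Theta\one_{y\in\C^T(x)\setminus\C^S(x)}\big]\le\sum_{s\in S\setminus T}\E\big[\Theta\one_{s\in\C^{S_{j+1}}(x)}\big]\tau^T(s,y).
\end{equation}
Write $e_j=e(S_j,x,\Theta)$ and $e_0=e(S,x,\Theta)$. By Theorem \ref{mix} the expectation on the right is at most $(e_{j+1}+\eps)\ell^\delta\bt(s-x)$. Take $T=S_j$, sum over $y$ and use (\ref{hits}). We get $e_j\le e_0+\kappa^2e_{j+1}+\eps$. Since $e_n\preceq1$ and $n$ is as large as we please, iteration gives $e_1,e_2\le(1+2\kappa^2)e_0+\eps$. This is (\ref{slow}).

For (\ref{armpoint}) take $T=S_1\cup(S\cap B_{r_1}(y))$. Theorem \ref{mix} evaluates the connection off $T$. We bound (\ref{cut2}) using (\ref{hits}), the inequality $\tau^T(s,y)\lesssim(e(S\cap B_{r_2}(y),y)+\eps)\bt(s-y)$, and the previous paragraph at $y$.

For (\ref{armsmooth}) take $T=S_1$, and let $\Delta$ denote the decrease when $T$ is replaced by $S$. By (\ref{cut2}) and (\ref{hits}), $\E[\Theta\Delta X_f]\lesssim\kappa^2e_1\bt*f(x)+\eps\chi$. Here the pairs with $|s-y|\le r_*$ contribute $\preceq r_*^2$. For the first kind of majorant we are done, since $\Delta\Phi\le\Delta X_f$. For the second kind,
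\[
\E[\Theta\Delta(X_{f_1}X_{f_2})]\le2\E[\Theta X_{f_*}\Delta X_{f_*}]\le2\E[\Theta\Delta X_{f_*}]^{1/2}\E[\Theta X_{f_*}^3]^{1/2},
\]
and Theorem \ref{mix}(ii) and (\ref{third}) bound the last factor.
\end{proof}

\subsection{Deleting one vertex}
Let $z\notin T$, and let $K_1,K_2,\dots$ be the clusters into which $K=\C^T(z)$ falls when $z$ is deleted. Define
\[
D(T,z)=\E\sum_i\Phi_1(K_i)\Phi_2(K\setminus K_i).
\]
Each $\Phi_i$ is an observable or a point indicator $\one_{v\in\cdot}$ with $|v-z|\ge R_1$. In the second case $u_i(z)=\tau(v,z)$. Note that
\begin{equation}\label{Dtau}
D(T,z)=\tau^Tf(v)-\tau^{T\cup\{z\}}f(v)\qquad\text{if }\Phi_1=\one_{v\in\cdot},\ \Phi_2=X_f.
\end{equation}
If a set $K'$ contains $n\ge1$ neighbors of $0$, put $\omega(K')=(1-(1-p)^n)/n$, and otherwise put $\omega(K')=0$. Define
\[
\Theta_T(K')=\omega(K')\,e\big((T\cup K')\cap B_{\rho_2},0\big),\qquad\cc(T)=\sum_{z'\sim0}e\big((T\cap B_{\rho_1})\cup\{0\},z',\Theta_T\big).
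\]

\begin{lemma}\label{vertex}
The function $\cc$ is $\rho_1$-local at $0$. If $T$ is thin, then $D(T,z)\le\cc(T-z)u_1(z)u_2(z)+\eps\chi^2$, where one factor $\chi$ is replaced by $\bt(v-z)$ for each point indicator. If $T$ is regular and $\Phi_1,\Phi_2$ have majorants, then
\begin{equation}\label{D1}
D(T,z)=\cc(T-z)\big(u_1u_2+\tO(\kappa\bar u_1\bar u_2)\big)(z)+O(\eps\chi^2).
\end{equation}
If instead $\Phi_1=\one_{v\in\cdot}$, then for a function $\iota\ge0$ independent of $T$, with $\sum\iota\le\eps\chi$,
\begin{equation}\label{D2}
D(T,z)=\cc(T-z)e(T,v)\big(\tau(v,z)u_2(z)+\tO(\kappa\bt(v-z)\bar u_2(z))\big)+O(\chi\iota(v-z)).
\end{equation}
\end{lemma}
\begin{proof}
Take $z=0$. Condition on the cluster $K'=\C^{T\cup\{0\}}(z')$ of a neighbor $z'$ of $0$. We get the exact formula
\[
D(T,0)=\sum_{z'\sim0}\E\big[\omega(K')\Phi_1(K')\,\varphi(T\cup K')\big],\qquad\varphi(S)=\E\Phi_2(\C^S(0)).
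\]
Apply Lemma \ref{distant} to $\varphi$, with $r=\rho_2$. This turns $\omega\varphi$ into $\Theta_T(K')u_2(0)$, with the stated errors. Then apply it to $K'$, with $\Theta=\Theta_T$ and $r=\rho_1$. Moving from $z'$ to $0$ costs $\eps$, by Lemma \ref{holder}. In the two-sided estimates, irregular $K'$ are handled by Lemma \ref{regular}. For (\ref{D2}) we take $\iota(v)=\eps\bt(v)+\ell^C\sum_{z'\sim0}\prob(z'\lr v,\ \C(z')\text{ is not regular})$.

For locality, add a vertex $s$ to $T$. By (\ref{cut}), the changes in $\chi^{-1}\E|K'|$, and in $\Theta_T$ at fixed $K'$, are $\preceq\jb s^{-4}$. A vertex $y$ leaves $K'$ only if $\{z'\lr s\}\circ\{s\lr y\}$ occurs. By BK the resulting change in $\cc$ is
\[
\preceq\sum_{|y|\le\rho_2}\jb y^{-4}\big(\jb s^{-2}\jb{y-s}^{-4}+\jb s^{-4}\jb{y-s}^{-2}\big)\preceq\jb s^{-4}.\qedhere
\]
\end{proof}

\subsection{Branch points}
For a function $F\ge0$ of finite sets, let $\Sigma(T)$ be the expected sum of $F$ over all clusters off $T$. Conditioning on $\C(x)$ gives $\Sigma(\emptyset)=\E F(\C(x))+\E\Sigma(\C(x))$. Delete the vertices of $\C(x)$ in lexicographic order. We obtain
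\begin{equation}\label{ward}
\E F(\C(x))=\E\sum_{z\in\C(x)}D_F(\C(x)_{<z},z),\qquad D_F(T,z)=\E\Big[F(K)-\sum_iF(K_i)\Big],
\end{equation}
where $S_{<z}$ is the part of $S$ preceding $z$. We use this for
\[
F=X_{f_1}X_{f_2},\qquad F=\xi^{-4}X_{f_1}X_{f_2}X_{f_3},\qquad F=\xi^8\big(e^{-X_f/\xi^4}-1+X_f/\xi^4\big).
\]
The identity is first derived for finitely supported test functions, and extends to the others by monotone convergence.

In each case $F(K\cup K')-F(K)-F(K')$, for disjoint sets, is a positive combination of terms $\Phi_1(K)\Phi_2(K')+\Phi_1(K')\Phi_2(K)$. Then $D_F$ is the same combination of the quantities $D$, up to the terms involving $z$ itself or three different $K_i$. By BK these terms are $\preceq\chi+\xi^{-4}\chi^3\le\eps\chi^2$.

Let $\bar\cc=\chi^{-1}\E[|\C|\cc(\C_{<0})]$. For $|z-x|\ge R_1$, Theorem \ref{mix} gives
\[
\E\big[\one_{z\in\C(x)}\cc(\C(x)_{<z}-z)\big]=\bar\cc\,\tau(x,z)+O(\eps\bt(x-z)).
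\]
The $z$ with $|z-x|<R_1$, and irregular $\C(x)$, contribute $O(\eps\chi^3)$ to (\ref{ward}). By Lemma \ref{vertex}, a pair $(\Phi_1,\Phi_2)$ therefore contributes at most $\bar\cc\,\tau*(u_1u_2)+\eps\chi^3$ to $\E F(\C(\cdot))$. If the pair has majorants, it contributes
\begin{equation}\label{branch}
\bar\cc\,\tau*(u_1u_2)+\tO\big(\kappa\bar\cc\,\bt*(\bar u_1\bar u_2)\big)+O(\eps\chi^3).
\end{equation}
The case $F(K)=|K|^2$ identifies the constant: $\bar\cc=V(1+\tO(\kappa))$. The exponential case, in which $\Phi_1=\Phi_2$ and the coefficient is $\frac12$, is part (e).

Next take $F=\one_{x_1,x_2\in\cdot}$ and $x=x_3$, so that $\Sigma(T)=\tau^T(x_1,x_2)$. Use the upper bound of Lemma \ref{vertex} with two point indicators, and use (\ref{cut}) for the $z$ within distance $R_1$ of some $x_i$. This proves (d), in fact whenever the $x_i$ are at least $\rho$ apart.

Let $f$ be $\tau$ multiplied by a radial cutoff which vanishes on $B_{\rho+\rho'}$, equals $1$ outside $B_{\rho+2\rho'}$, and is linear in between. By Lemma \ref{holder}, $\xi^4f$ is a test function. Consider the two pairs
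\[
(f_*,\nu)=(1,\chi),\qquad(f_*,\nu)=\Big(1+\frac{\chi^2f}{Z^3},\ \chi+\frac{\chi\xi^2}{(\rho+|\cdot|)^2}\Big).
\]
Both satisfy $\bt*f_*\lesssim\nu$ and $\bt*\nu^2\lesssim\chi^2\nu$. The upper bound preceding (\ref{branch}) needs no majorants. Applying it first to $X_{f_*}^2$ and then to $X_{f_*}^3$ proves (\ref{third}). So we may use (\ref{branch}) for $F=|K|X_f$ and for $F=|K|^2X_f$. With $\nabla$ as in part (c), we get
\begin{equation}\label{moments}
\begin{aligned}
\E[|\C|X_f(\C)]&=V\chi\nabla+\tO(\kappa V\chi Z^3),\\
\E[|\C|^2X_f(\C)]&=V^2\chi^3\nabla+2V^2\chi^2\tau^{*4}(0)+\tO(\kappa V^2\chi^3Z^3).
\end{aligned}
\end{equation}
Note that $\nabla\lesssim Z^3$. Similarly, expand $|x-z|^2$ into products, split these into positive and negative parts, and truncate them beyond distance $\ell^4\xi$. Then (\ref{branch}) gives
\begin{equation}\label{moment2}
\E\sum_{x,z\in\C}|x-z|^2f(z)=V\chi M_2(\tau\cdot(\tau*\tau))+V\nabla M_2(\tau)+\tO(\kappa V\chi Z^3\xi^2).
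\end{equation}
If $f$ is built from $\bt$ instead of $\tau$, the same argument shows that these three expectations are $\lesssim V\chi Z^3$, $V^2\chi^3Z^3$ and $V\chi Z^3\xi^2$.

\subsection{Two adjacent clusters}
It remains to prove (c) and the first two bounds in (a). For $r\ge L$ put $\Theta_r(K)=\sum_vJ(v)e(K\cap B_r,v)$ and $A_r=e(\emptyset,0,\Theta_r)$. By (\ref{russo}), $A=A_\infty$. By (\ref{slow}) and Lemma \ref{regular},
\[
A\le A_\rho\le A_{\rho_1}\le A(1+O(\kappa)).
\]
We split the obstacle in (\ref{russo}) at distance $\rho$. For $j\in\{0,1\}$ define
\[
H_j(x,y)=\sum_vJ(v)\,\E\big[|\C|^j\one_{x\in\C}\,(\tau^{\C\cap B_\rho}-\tau^\C)(v,y)\big]\ge0,
\]
and let $H(x)=\sum_uH_0(-u,x-u)$. For $|x|,|y|\ge R_0$, two applications of Theorem \ref{mix} give
\[
\sum_vJ(v)\,\E[\one_{x\in\C}\tau^{\C\cap B_\rho}(v,y)]=A_\rho\tau(x)\,J*\tau(y)+O(\eps\bt(x)\bt(y)).
\]
For other $x,y$ the left side is at most $\tau(x)J*\tau(y)$. Summing, we get
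\begin{equation}\label{split}
\partial_\beta\tau=A_\rho\tau*J*\tau-H+O(\eps\chi\bt),\qquad A\chi^2=A_\rho\chi^2-\textstyle\sum_xH(x).
\end{equation}

To evaluate $H_j$, delete the vertices $z\in\C\setminus B_\rho$ in lexicographic order and use (\ref{Dtau}). Just before $z$ is deleted, the obstacle is $T=(\C\cap B_\rho)\cup\C_{<z}$. Let $w(x,y)$ be $1$ or $|x-y|^2/\xi^2$. Irregular $\C$ are negligible by Lemma \ref{regular}. The $z$ with $|z|\le\rho+2\rho'$ are negligible by (\ref{cut}), since $\E[|\C|^{1+j}\one_{z\in\C}]\preceq\xi^{2+4j}|z|^{-2}$.

For the other $z$ we use (\ref{D2}). The last bound also disposes of the term with $\iota$. We have $\cc(T-z)=\cc(\C_{<z}-z)$, and by (\ref{slow}) we may replace $e(T,v)$ by $e(\C\cap B_{\rho_1},v)$. So $\sum_{x,y}wH_j$ has main term
\[
\E\Big[|\C|^j\sum_{x,z\in\C}\Theta_{\rho_1}(\C)\,\cc(\C_{<z}-z)\,f(z)\sum_y\tau(z,y)w(x,y)\Big].
\]
The error is $\eps\chi^2\xi^{4j}$ plus $\tO(\kappa)$ times the same expression built from $\bt$. In both expressions Corollary \ref{lln}, with $R=R_1$, replaces the two local functions by $A_{\rho_1}\bar\cc=AV(1+\tO(\kappa))$. Since $\sum_y\tau(z,y)|x-y|^2=\chi|x-z|^2+M_2(\tau)$ and $V^2Z^3\lesssim1/\ell$, formulas (\ref{moments}) and (\ref{moment2}) yield
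\begin{align*}
\textstyle\sum_xH(x)&=A\chi^2\big[V^2\nabla+\tO(\kappa/\ell)\big],\\
M_2(H)&=AV^2\big[\chi^2M_2(\tau\cdot(\tau*\tau))+2\chi\nabla M_2(\tau)\big]+\tO(\kappa A\chi^2\xi^2/\ell),\\
\textstyle\sum_{x,y}H_1(x,y)&=AV\chi^4\big[V^2\nabla+2V^2\tau^{*4}(0)/\chi+\tO(\kappa/\ell)\big].
\end{align*}

By (\ref{split}) and the first formula,
\begin{equation}\label{final}
A_\rho/A=1+V^2\nabla+\tO(\kappa/\ell),\qquad\EE=(A_\rho/A-1)\tau*J*\tau-H/A+O(\eps\chi\bt).
\end{equation}
Together with the second formula this gives the first bound in (a), and the formula for $M_2(\EE)$ in (c). By (\ref{russo3}) and Theorem \ref{mix}(ii),
\[
\partial_\beta\E|\C|^2=3A_\rho V\chi^4-3\textstyle\sum H_1+O(\eps\chi^4)=3AV\chi^4\big[1-2V^2\tau^{*4}(0)/\chi+\tO(\kappa/\ell)\big].
\]
This is the formula for $\dot V/V$. The first identity in (\ref{final}) holds throughout $[t-1,t]$ with the same scales. By Corollary \ref{stable}, applied first to $e(K\cap B_\rho,v)$ and then to $\Theta_\rho$, the number $A_\rho$ varies by $O(\eps)$ over this interval. This completes the proof of (c).

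Finally we bound $H$ pointwise. By (\ref{cut}),
\[
H_0(x,y)\le\sum_{|z|>\rho}\tau_3(0,x,z)\,J*\tau(z)\,\tau(z,y).
\]
For $|x|\le R_0$ we use instead $H_0(x,y)\le\tau(x)J*\tau(y)$, which contributes $\preceq R_0^2\bt$ to $H$. By the tree-graph inequality, the terms with $|x|>R_0$ and $|z-x|\le\rho$ contribute $\preceq\rho^4R_0^{-2}\bt$. To the remaining terms we apply (d), which we proved for points at least $\rho$ apart. With $P=\bt\cdot(\bt*(\bt\one_{|\cdot|>\rho}))$ we get
\[
H\lesssim V\,\bt*P*\bt+\eps\chi\bt\lesssim VZ^3\,\bt*\bt+\eps\chi\bt.
\]
By (H4), $VZ^3/A\lesssim L^{-6}a^{-1/7}\le\ell^{-1/7}$. So (\ref{final}) gives the second bound in (a) for $|x|\ge\xi/\ell$. For $|x|<\xi/\ell$ it follows from $|\EE|\le A^{-1}\tau*J*\tau$ and (\ref{conv}). This concludes the proof of Theorem \ref{key}. \qed

\end{document}
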